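\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\fmod}{mod}
\def\M{\mathcal{M}}
\def\rr{\mathfrak{r}}
\def\oX{\overline{X}}
\def\oO{\overline{\Omega}}

\title{Wild coalgebras and algebras are controlled wild}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach a number of loops to every finite dimensional indecomposable
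comodule, and we show that a coalgebra over an arbitrary field is wild
if and only if some comodule carries three loops. Ringel's controlled
wild conjecture follows: over an algebraically closed field, every wild
coalgebra and every wild finite dimensional algebra is controlled wild,
and a single indecomposable controlling object suffices. We also prove
one direction of Prest's conjecture, namely, a wild finite dimensional
algebra over any field has an undecidable theory of modules.
\end{abstract}

\maketitle

\section*{Introduction}

G\'omez-Torrecillas and Navarro showed in \cite{GN} that, over any
field, the valued Gabriel quiver decides whether a coalgebra is serial,
and they described the finite dimensional comodules in that case. At the
opposite end of the theory stand the wild coalgebras
\cite{Simson01,JMN}. Over an algebraically closed field a coalgebra is
either tame or wild, and not both. This is Drozd's theorem in finite
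dimension \cite{Drozd,CB}; the general case is due to Iovanov
\cite{Iovanov}, after work of Simson on Hom-computable coalgebras
\cite{Simson08}.

Wildness cannot be read on the Gabriel quiver. Moreover, its definition
embeds the modules over a free algebra without describing the morphisms
between their images, and in general the embedding cannot be made full.
Ringel conjectured that the extra morphisms can always be taken to be
those which factor through a suitable class of modules, that is, that
every wild algebra is \emph{controlled wild} \cite{Ringel02,Han}. Han
\cite{Han} gave a covering criterion and verified the conjecture for
several classes, among them local algebras and algebras with radical
square zero. Drozd is reported to have announced a proof of the
conjecture, but we do not know of a written version. A related conjecture
of Prest \cite[Chapter 17]{Prest88} predicts that a wild algebra has an
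undecidable theory of modules. This was proved for strictly wild algebras
by Prest \cite{Prest96}, and by Gregory and Prest \cite{GP} for algebras
which are controlled by finitely many indecomposable modules.

In this paper we prove both statements. In Section \ref{loops} we define
a number of loops $\ell(X)$ for each finite dimensional indecomposable
comodule $X$, extending the number of loops at a vertex of the Gabriel
quiver of a pointed coalgebra. In Section \ref{embedding} we show that
three loops produce an embedding controlled by one indecomposable
comodule (Theorem \ref{three}). In Section \ref{bounded} we show that
$\ell$ is unbounded on every wild coalgebra. These facts are combined in
Section \ref{ringel} into our main result, Theorem \ref{main}, which holds
over an arbitrary field. It yields Ringel's conjecture with a single
indecomposable controlling object (Corollary \ref{controlled}), the
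realization of all algebras as endomorphism algebras modulo a nilpotent
ideal, a property studied by Simson in \cite{Simson05} (Corollary
\ref{corner}), and the undecidability of wild algebras (Corollary
\ref{undecidable}).

The proof of Theorem \ref{main} uses neither bocses nor Drozd's theorem.
Section \ref{embedding} is a version of Ringel's simplification
\cite{Ringel76} for a relative exact structure in the sense of Auslander
and Solberg \cite{AS}. The comparison between linear and quadratic numbers
of parameters in Section \ref{bounded} is the classical way of proving
that a wild algebra is not tame, see \cite{Pena}. The new ingredient is
an induction which passes from $X$ to the smallest quotient of $X$
through which all its nilpotent endomorphisms factor.

Throughout, $K$ is a field, $C$ is a $K$-coalgebra, unadorned tensor
products are over $K$, and functors are $K$-linear. We write $\M^C$ and
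$\M^C_f$ for the categories of all and of finite dimensional right
$C$-comodules, which we regard as left $C^*$-modules. For an algebra $A$,
the categories of all and of finite dimensional left modules are
$\Mod A$ and $\fmod A$. If $A$ is finite dimensional then
$\Mod A=\M^{A^*}$, so everything said about coalgebras applies to finite
dimensional algebras.

We put $R=K\langle x,y\rangle$, and $\Gamma$ denotes the path algebra of
the quiver with two vertices and three parallel arrows. For every finitely
generated algebra $B$ there is a fully faithful exact functor
$\Mod B\to\Mod R$ which preserves finite dimension \cite{Brenner}.

A functor $F$ \emph{reflects isomorphism classes} if $FM\cong FN$ implies
$M\cong N$. We call $C$ \emph{wild} if there is an exact functor
$\fmod\Gamma\to\M^C_f$ which reflects isomorphism classes. The usual
definition also requires that indecomposables be preserved. We shall not
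need this, and for algebraically closed $K$ the two definitions agree by
Theorem \ref{main}.

For a comodule $Z$, let $\Hom_C(Y,Y')_Z$ be the space of morphisms
$Y\to Y'$ which factor through a direct sum of copies of $Z$. Following
\cite{Han}, we say that $C$ is \emph{controlled wild}, controlled by the
finite dimensional comodule $Z$, if there is a faithful exact functor
$F:\fmod R\to\M^C_f$ such that
$$\Hom_C(FM,FN)=F\Hom_R(M,N)\oplus\Hom_C(FM,FN)_Z$$
for all $M$ and $N$, the second summand being contained in the radical of
the category $\M^C_f$. The general definition allows a class of comodules
in place of $Z$.

\section{Loops at an indecomposable comodule}\label{loops}

The loops of the Gabriel quiver come from the self-extensions of simple
comodules. For an arbitrary indecomposable comodule we shall keep only
those self-extensions which do not interfere with its nilpotent
endomorphisms. All comodules in this section are finite dimensional.

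Let $X$ be indecomposable. We put
$$J_X=\rad\End_C(X),\qquad D_X=\End_C(X)/J_X,$$
$$tX=\bigcap_{j\in J_X}\Ker j,\qquad \oX=X/tX.$$
Thus $D_X$ is a division algebra.

\begin{lemma}\label{bar}
The following statements hold:
\begin{enumerate}[$(a)$]
\item $tX$ is a non-zero left vector space over $D_X$.
\item Every morphism $X\to\oX$ vanishes on $tX$.
\item An endomorphism of $X$ lies in $J_X$ if and only if it vanishes on
$tX$, if and only if it factors through $\oX$.
\item Every composite $\oX\to X\to\oX$ lies in $\rad\End_C(\oX)$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(a)$ holds because $J_X$ is a nilpotent ideal. Each $j\in J_X$ induces a
morphism $j':\oX\to X$. None of the $j'$ is surjective, and their common
kernel is zero. Given $h:X\to\oX$, each $j'h$ is therefore non-invertible
and vanishes on $tX$. This proves $(b)$, and $(c)$ follows from $(a)$ and
$(b)$. Finally, $X$ is not a direct summand of the smaller comodule $\oX$,
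which gives $(d)$.
\end{proof}

Since we shall extend the ground field, it is convenient to give the next
definition in a more general setting. Let $X$ and $T$ be any comodules,
and let $\rr$ be a subspace of $\End_C(T)$ which contains all composites
$T\to X\to T$. For $\xi\in\Ext^1_C(X,X)$, represented by
$$0\longrightarrow X\longrightarrow Y\longrightarrow X\longrightarrow 0,$$
consider the following conditions:
\begin{enumerate}[(L1)]
\item Every morphism $T\to X$ lifts to $Y$, and every morphism $X\to T$
extends to $Y$.
\item Every composite $T\to Y\to T$ lies in $\rr$.
\item $\varphi\xi=\xi\varphi$ for every $\varphi\in\End_C(X)$.
\end{enumerate}
Here products denote push-outs and pull-backs, so (L1) says that $\xi u=0$
and $v\xi=0$ for all $u:T\to X$ and $v:X\to T$. If $\rr=\rad\End_C(T)$,
then (L2) says that $Y$ and $T$ have no common non-zero direct summand.
We denote by $L(X;T,\rr)$ the set of classes satisfying the three
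conditions.

\begin{lemma}\label{linear}
The following statements hold:
\begin{enumerate}[$(a)$]
\item The classes satisfying \textup{(L1)} and \textup{(L2)} form a
subspace of $\Ext^1_C(X,X)$, and so does $L(X;T,\rr)$.
\item Let $a:X\to X'$ and $b:X'\to X$ be morphisms, where $\rr$ also
contains all composites $T\to X'\to T$. If $\xi$ satisfies \textup{(L1)}
and \textup{(L2)}, then so does $a\xi b$.
\item If $C$ is finite dimensional, the formation of $L(X;T,\rr)$ commutes
with extensions of the ground field.
\end{enumerate}
\end{lemma}

\begin{proof}
Conditions (L1) and (L3) are linear. Write $Y=X\oplus X$, with
$\lambda\in C^*$ acting by
$\lambda(w',w)=(\lambda w'+z(\lambda)w,\lambda w)$ for a cocycle $z$. A
lifting of $u:T\to X$ and an extension of $v:X\to T$ are given by linear
maps $u':T\to X$ and $v':X\to T$ such that
$$z(\lambda)u=u'\lambda-\lambda u',\qquad
vz(\lambda)=\lambda v'-v'\lambda,$$
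and their composite is $vu'+v'u$. The maps $u'$ and $v'$ are unique up to
adding morphisms of comodules. Hence, for $\xi$ satisfying (L1), the class
$$\langle v,\xi,u\rangle=vu'+v'u\in\End_C(T)/\rr$$
does not depend on the choices. The formulas show that it is trilinear and
that $\langle v,a\xi b,u\rangle=\langle va,\xi,bu\rangle$. Condition (L2)
means that $\langle v,\xi,u\rangle=0$ for all $u$ and $v$. This proves
$(a)$ and $(b)$. It also proves $(c)$, because $\Hom$ and $\Ext^1$ commute
with field extensions.
\end{proof}

Let $X$ be indecomposable again. By a \emph{loop} at $X$ we mean an element
of
$$L(X)=L\bigl(X;\oX,\rad\End_C(\oX)\bigr).$$
By Lemma \ref{bar}$(c)$, a class satisfying (L1) is annihilated by $J_X$
on both sides. The classes satisfying (L1) and (L2) therefore form a
$D_X$-bimodule, and $L(X)$ is the set of its elements which commute with
$D_X$. The \emph{number of loops} $\ell(X)$ is the dimension of $L(X)$ over
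the centre of $D_X$.

\begin{lemma}\label{independent}
Loops at $X$ which are linearly independent over the centre of $D_X$ are
linearly independent over $D_X$.
\end{lemma}

\begin{proof}
Otherwise take a shortest relation $\sum d_i\xi_i=0$, with one coefficient
equal to $1$. For $d\in D_X$ the relation $\sum(dd_i-d_id)\xi_i=0$ is
shorter. Hence all the $d_i$ are central, a contradiction.
\end{proof}

\begin{example}\label{twoloops}
If $C$ is pointed and $S$ is simple, then $\overline S=0$ and $\ell(S)$ is
the number of loops at $S$ in the Gabriel quiver. Let $K$ be algebraically
closed. The path coalgebra of the quiver with one vertex and two loops
(cf.\ \cite[Example 5.1]{GN}) is wild, while its subcoalgebra spanned by
the vertex and the two arrows is tame. Both have $\ell(S)=2$. Thus two
loops do not imply wildness, and simple comodules alone cannot detect it.
\end{example}

\section{The embedding defined by three loops}\label{embedding}

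In this section $X$ is a finite dimensional indecomposable comodule with
$\ell(X)\geq3$. We write $J=J_X$ and $D=D_X$, and we fix loops
$\xi_0,\xi_1,\xi_2$ which are linearly independent over $D$. Let
$e_0,e_1,e_2$ be the standard basis of $K^3$, and let
$$0\longrightarrow X\longrightarrow Z\longrightarrow X\otimes K^3
\longrightarrow 0$$
be the extension whose restriction to $X\otimes e_i$ is $\xi_i$. Replacing
$C$ by the coefficient coalgebra of $Z$, we may suppose that $C$ is finite
dimensional. The functors $\Hom_C(T,-)$ and $\Ext^1_C(T,-)$ then commute
with direct sums for each finite dimensional $T$.

By a \emph{pair} $P=(V,U)$ we mean a vector space $V$, of any dimension,
with a subspace $U\subseteq K^3\otimes V$. A morphism $(V,U)\to(V',U')$ is
a linear map $f:V\to V'$ such that $(1\otimes f)(U)\subseteq U'$. Let
$Y(P)$ be the inverse image of $X\otimes U$ in $Z\otimes V$. This defines
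a functor, together with natural exact sequences
\begin{equation}\label{sequence}
0\longrightarrow X\otimes V\overset{\iota}{\longrightarrow}Y(P)
\overset{\pi}{\longrightarrow}X\otimes U\longrightarrow 0.
\end{equation}
By (L1), every morphism $\oX\to X\otimes U$ lifts to $Y(P)$. Also, for any
vector space $W$, every morphism $X\otimes V\to\oX\otimes W$ extends to
$Z\otimes V$, as one sees on each copy of $X$.

We identify $\bigoplus_iD\xi_i$ with $D\otimes K^3$. The connecting map
obtained by applying $\Hom_C(X,-)$ to (\ref{sequence}) is then the
composite
\begin{equation}\label{connecting}
\End_C(X)\otimes U\twoheadrightarrow D\otimes U\subseteq
D\otimes K^3\otimes V\subseteq\Ext^1_C(X,X)\otimes V.
\end{equation}

To go in the opposite direction we use the functor
$$G(Y)=\Hom_C(X,Y)/\{h\mid h(tX)=0\}$$
from comodules to right $D$-vector spaces. It commutes with direct sums
and preserves monomorphisms. By Lemma \ref{bar}, $G(\oX)=0$ and
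$G(X\otimes V)=D\otimes V$.

\begin{lemma}\label{G}
For every pair $P=(V,U)$, the map $G(\iota):D\otimes V\to G(Y(P))$ is
bijective.
\end{lemma}

\begin{proof}
Only surjectivity needs a proof. Let $h:X\to Y(P)$. Then $\pi h$ lies in
the kernel $J\otimes U$ of (\ref{connecting}), so it factors through the
projection $X\to\oX$. Lifting the resulting morphism $\oX\to X\otimes U$,
we obtain $h':X\to Y(P)$ with $h'(tX)=0$ and $\pi h'=\pi h$. Now $h-h'$
factors through $\iota$.
\end{proof}

A $D$-linear map $D\otimes V\to D\otimes V'$ is an element of
$D\otimes\Hom_K(V,V')$, since $D$ is finite dimensional. We regard $G(g)$
in this way for any $g:Y(V,U)\to Y(V',U')$.

\begin{proposition}\label{full}
Let $P=(V,U)$ and $P'=(V',U')$ be pairs.
\begin{enumerate}[$(a)$]
\item $G$ maps $\Hom_C(Y(P),Y(P'))$ onto $D\otimes\Hom(P,P')$.
\item If $g:Y(P)\to Y(P')$ satisfies $G(g)=0$, then $g$ extends to
$Z\otimes V$. Moreover, $g$ factors through a direct sum of copies of
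$\oX\oplus X$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $g:Y(P)\to Y(P')$. Lift $G(g)$ to an element $\alpha$ of
$\End_C(X)\otimes\Hom_K(V,V')$, viewed as a morphism
$X\otimes V\to X\otimes V'$. Then $g\iota-\iota'\alpha$ vanishes on
$tX\otimes V$, so it factors through the projection
$X\otimes V\to\oX\otimes V$. This projection extends to $Z\otimes V$.
Hence $g=g_1+g_2$, where $g_1$ is a composite
$$Y(P)\subseteq Z\otimes V\longrightarrow\oX\otimes V\longrightarrow Y(P')$$
and $g_2\iota=\iota'\alpha$.

$(a)$. The map $g_2$ gives a morphism between the sequences
(\ref{sequence}) of $P$ and $P'$. By the naturality of
(\ref{connecting}), the map
$D\otimes K^3\otimes V\to D\otimes K^3\otimes V'$ induced by $G(g)$ sends
$D\otimes U$ into $D\otimes U'$. Expanding $G(g)$ in a $K$-basis of $D$,
we find that $G(g)\in D\otimes\Hom(P,P')$.

Conversely, let $\varphi\in\End_C(X)$ and $f\in\Hom(P,P')$. By (L3), there
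is an endomorphism $\psi$ of $Z$ which induces $\varphi$ on $X$ and
$\varphi\otimes1$ on $X\otimes K^3$. Then $\psi\otimes f$ restricts to a
morphism $g:Y(P)\to Y(P')$ with $G(g)=(\varphi+J)\otimes f$.

$(b)$. Take $\alpha=0$. Then $g_2$ factors through $\pi$. Since $U$ is a
direct summand of $K^3\otimes V$, the map $\pi$ extends to $Z\otimes V$.
Both assertions follow.
\end{proof}

\begin{theorem}\label{three}
Let $X$ be a finite dimensional indecomposable comodule with
$\ell(X)\geq3$, and let $D$ and $Z$ be as above. Then $Z$ is
indecomposable, and there is an exact functor $F:\Mod R\to\M^C$, given by
tensoring with a bimodule which is free of rank $2\dim_KX$ over $R$, with
the following properties:
\begin{enumerate}[$(a)$]
\item For all $R$-modules $M$ and $N$ there are isomorphisms
$$\Hom_C(FM,FN)/\Hom_C(FM,FN)_Z\cong D\otimes\Hom_R(M,N),$$
which respect composition and send the class of $Ff$ to $1\otimes f$.
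\item The spaces $\Hom_C(FM,FN)_Z$ form a nilpotent ideal of the full
subcategory whose objects are the comodules $FM$.
\end{enumerate}
\end{theorem}

\begin{proof}
For an $R$-module $M$ consider the pair
$$P_M=\bigl(M,\{e_0\otimes v+e_1\otimes xv+e_2\otimes yv\mid v\in M\}\bigr),$$
and put $FM=Y(P_M)$. By (\ref{sequence}), $FM$ is naturally an extension of
$X\otimes M$ by $X\otimes M$. Hence $F$ is exact and commutes with direct
sums, so $F\cong F(R)\otimes_R-$, and $F(R)$ is free of the stated rank.
Observe that $X=Y(K,0)$ and $Z=Y(K,K^3)$. Comparing the coefficients of
$e_0,e_1,e_2$, we get $\Hom(P_M,P_N)=\Hom_R(M,N)$ and
\begin{equation}\label{vanish}
\begin{gathered}
\Hom((K,K^3),P_N)=0,\\
\Hom(P_M,(K,0))=0,\qquad \Hom((K,K^3),(K,0))=0.
\end{gathered}
\end{equation}

By Proposition \ref{full}$(a)$ and the first equality in (\ref{vanish}),
$G$ annihilates every morphism $Z\to FN$. It therefore annihilates
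$\Hom_C(FM,FN)_Z$. By Proposition \ref{full}$(b)$, this space is the whole
kernel of $G$ on $\Hom_C(FM,FN)$, and $(a)$ follows.

Now put $T=\oX\oplus X$, and let $Y=Y(V,U)$ be either $Z$ or one of the
$FM$. We claim that every composite $T\to Y\to T$ lies in
$\rad\End_C(T)$. As $X$ is not a direct summand of $\oX$, it is enough to
consider the two diagonal components.

By (\ref{vanish}), $G$ annihilates every morphism $Y\to X$. Thus every
composite $X\to Y\to X$ lies in $J$.

Next, every morphism $Y\to\oX$ extends to $Z\otimes V$. Indeed, its
restriction to $X\otimes V$ extends, and the remaining difference factors
through $\pi$, which extends too. So it suffices to consider composites
$\oX\to Z\to\oX$. Let $Z_i\subseteq Z$ be the inverse image of
$X\otimes e_i$, which is the middle term of $\xi_i$. By (L1), a morphism
$\oX\to Z$ is a sum of morphisms into the $Z_i$. The claim now follows from
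(L2).

Choose $n\geq1$ with $(\rad\End_C(T))^n=0$. Take $n+1$ composable morphisms
between comodules of the above kind, all annihilated by $G$. By
Proposition \ref{full}$(b)$, each of them factors through a direct sum of
copies of $T$. Their composite thus factors through a product of $n$
column-finite matrices over $\rad\End_C(T)$, and it is zero. This proves
$(b)$. It also shows that the surjection $G:\End_C(Z)\to D$ has nilpotent
kernel, so $Z$ is indecomposable.
\end{proof}

\section{Loops and numbers of parameters}\label{bounded}

We now prove that a wild coalgebra has comodules with arbitrarily many
loops. The idea is that the deformations of $X$ which leave $\oX$ fixed
are tangent to loops. If $\ell$ were bounded, an induction would show that
the comodules of dimension $d$ depend on a number of parameters which is
linear in $d$, whereas wildness makes this number quadratic. We measure
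parameters by transcendence degrees if $K$ is infinite, and by counting if
$K$ is finite.

\begin{lemma}\label{reduction}
Let $C$ be wild. There are a finite dimensional subcoalgebra $H$, with dual
algebra $A=H^*$, and an algebra map $A\to M_r(R)$ such that the induced
functor
$$\Phi:\fmod R\to\fmod A,\qquad \Phi M=M^r,$$
reflects isomorphism classes.
\end{lemma}

\begin{proof}
Let $F_0:\fmod\Gamma\to\M^C_f$ be as in the definition of wildness, and let
$H$ be the coefficient coalgebra of $B=F_0(\Gamma)$. By exactness,
$F_0\cong B\otimes_\Gamma-$ and $B$ is projective over $\Gamma$. Compose
$F_0$ with the full embedding $R^2\otimes_R-$ which sends $M$ to the
representation $(M,M;1,x,y)$ of $\Gamma$. The resulting bimodule
$B\otimes_\Gamma R^2$ is free of finite rank over $R$, because each
indecomposable summand of $B_\Gamma$ contributes one copy of $R$.
\end{proof}

We fix $A$, $r$ and $\Phi$. In the rest of this section all modules are
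finite dimensional, and a field written as a subscript denotes extension
of scalars.

Let $\Rep_d\subseteq\mathbb A^s$, where $s=d^2\dim_KA$, be the affine scheme
of $A$-module structures on a space of dimension $d$. For a field
$k\supseteq K$ and $Y\in\Rep_d(k)$, the $\GL_d$-orbit of $Y$ has dimension
$$o(Y)=d^2-\dim_k\End_{A_k}(Y).$$
A tangent vector $v$ at $Y$ is a point $Y_v$ over $k[\varepsilon]$,
$\varepsilon^2=0$, and it gives a self-extension
$0\to\varepsilon Y_v\to Y_v\to Y\to0$. By Voigt's lemma, see
\cite{Gabriel}, this defines a linear surjection from the tangent space
onto $\Ext^1_{A_k}(Y,Y)$. Its kernel is the image of the differential of
the orbit map and has dimension $o(Y)$.

\begin{lemma}\label{equations}
Let $T$ be an $A_k$-module of dimension at most $d$, and let $\rr$ be a
subspace of $\End_{A_k}(T)$. There is a finite set $\mathcal P(T,\rr)$ of
polynomials on $\mathbb A^s$ with coefficients in $k$, whose number and
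degrees are bounded in terms of $A$ and $d$ only, with the following
property.

Let $k'\supseteq k$ be a field, and let $Y\in\Rep_d(k')$ be such that
$\rr_{k'}$ contains all composites $T_{k'}\to Y\to T_{k'}$. Let $v$ be a
tangent vector at $Y$ such that each member of $\mathcal P(T,\rr)$ which
vanishes at $Y$ also vanishes at $Y_v$. Then the class of $Y_v$ lies in
$L(Y;T_{k'},\rr_{k'})$.
\end{lemma}

\begin{proof}
The spaces $\Hom(T,Y)$, $\Hom(Y,T)$ and $\End(Y)$ are the kernels of three
matrices $Q_1,Q_2,Q_3$, whose entries are polynomials over $k$ of degree at
most one in the coordinates of $Y$. By a \emph{Cramer vector} of order
$\rho\geq0$ of a matrix we mean the vector of signed maximal minors of a
$\rho\times(\rho+1)$ submatrix, completed by zeros. If, over a commutative
ring, some minor of order $\rho$ is invertible and all minors of order
$\rho+1$ vanish, then these vectors generate the kernel.

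Let $\mathcal P(T,\rr)$ consist of all the minors of $Q_1,Q_2,Q_3$ and of
the polynomials $\lambda(q\circ p)$. Here $p$ and $q$ run through the
Cramer vectors of $Q_1$ and $Q_2$, viewed as matrices of linear maps, and
$\lambda$ runs through a basis of the linear forms on $\End_k(T)$ which
vanish on $\rr$.

To check the property we may suppose $k'=k$. Let $\rho_i$ be the rank of
$Q_i(Y)$. The minors of order $\rho_i+1$ vanish at $Y$, and hence at $Y_v$.
So the kernels of $Q_i(Y)$ and $Q_i(Y_v)$ are both generated by the Cramer
vectors of order $\rho_i$. In particular, all morphisms $T\to Y$, $Y\to T$
and $Y\to Y$ lift to $k[\varepsilon]$-linear morphisms
$$T[\varepsilon]\to Y_v,\qquad Y_v\to T[\varepsilon],\qquad Y_v\to Y_v.$$
The last lifting gives (L3). Morphisms of the first kind correspond
bijectively to $A_k$-morphisms $T\to Y_v$, by restriction. Those of the
second kind correspond bijectively to $A_k$-morphisms $Y_v\to T$, by taking
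the coefficient of $\varepsilon$. Under these bijections the first two
liftings give (L1).

For $p$ and $q$ of orders $\rho_1$ and $\rho_2$, the polynomial
$\lambda(q\circ p)$ vanishes at $Y$ by hypothesis, and hence at $Y_v$.
Every composite $T[\varepsilon]\to Y_v\to T[\varepsilon]$ therefore lies in
$\rr+\varepsilon\rr$. Taking the coefficient of $\varepsilon$ gives (L2).
\end{proof}

If $\ell(X)\leq c$ for all indecomposable $A$-modules $X$, where $c$ is a
positive integer, then Lemma \ref{bar}$(a)$ gives
\begin{equation}\label{bound}
\dim L(X)\leq c\,\dim tX\qquad\text{for every indecomposable }X,
\end{equation}
the dimensions being taken over the ground field. We show that this is
impossible.

\begin{proposition}\label{infinite}
If $K$ is infinite, then \textup{(\ref{bound})} fails for every $c$.
\end{proposition}

\begin{proof}
Assume (\ref{bound}). Since $K$ is infinite, it has an elementary extension
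$\Omega$ of infinite transcendence degree. For modules of a fixed
dimension, both (\ref{bound}) and the fact that $\Phi$ reflects isomorphism
classes are first order statements about matrices, with parameters in $K$.
So both remain true over $\Omega$.

Let $\oO$ be an algebraic closure of $\Omega$, and let $Y$ be an
$A_\Omega$-module. A \emph{model} of $Y$ consists of an algebraically
closed field $k$ with $K\subseteq k\subseteq\oO$, an $A_k$-module $T$ and a
subspace $\rr\subseteq\End(T)$, such that some isomorphism
$T_{\oO}\cong Y_{\oO}$ carries $\rr_{\oO}$ onto $(\rad\End(Y))_{\oO}$. Let
$p(Y)$ be the least transcendence degree over $K$ of the field of a model.

\medskip
\noindent\emph{Step 1. If $X$ is indecomposable, then
$p(X)\leq p(\oX)+\dim_\Omega L(X)$.}

Choose a model $(k,T,\rr)$ of $\oX$ of least transcendence degree. Put
$d=\dim X$, $o=o(X)$ and $l=\dim_\Omega L(X)$. Let
$\mathcal O\subseteq\Rep_d(\oO)$ be the orbit of $X_{\oO}$, and let
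$\mathcal Y$ be the smallest closed subvariety defined over $k$ which
contains $\mathcal O$. It is irreducible, since $\mathcal O$ is irreducible
and $k$ is algebraically closed.

Pick $Y\in\mathcal O$ outside the zeros of those members of
$\mathcal P(T,\rr)$ which do not vanish identically on $\mathcal O$. Each
member which vanishes at $Y$ then vanishes on $\mathcal Y$. By Lemma
\ref{equations}, the tangent space of $\mathcal Y$ at $Y$ is mapped into
$L(Y;T_{\oO},\rr_{\oO})$, which has dimension $l$ by Lemma
\ref{linear}$(c)$. Hence
$$\dim\mathcal Y\leq o+l.$$

Choose a coordinate projection $\mathbb A^s\to\mathbb A^o$ which is
dominant on $\mathcal O$, and so on $\mathcal Y$. The $k$-points are dense
in $\mathbb A^o$. Thus there is a $k$-point in the image of $\mathcal O$
whose fibre in $\mathcal Y$ has dimension $\dim\mathcal Y-o\leq l$. This
fibre is defined over $k$. A point $X'$ of $\mathcal O$ lying in it
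therefore has coordinates in an algebraically closed field $k'$ of
transcendence degree at most $l$ over $k$. By Lemma \ref{bar}$(c)$, $J_X$
is spanned by the composites $X\to\oX\to X$. So $k'$, $X'$ and the span of
the composites $X'\to T_{k'}\to X'$ form a model of $X$.

\medskip
\noindent\emph{Step 2. Every $A_\Omega$-module $Y$ satisfies
$p(Y)\leq c\dim Y$.}

We use induction on $\dim Y$, the case $Y=0$ being clear. If $Y$ is
indecomposable, Step 1 and (\ref{bound}) give
$$p(Y)\leq c\dim\overline Y+c\dim tY=c\dim Y.$$
In general, write $Y=\bigoplus X_i^{n_i}$ with pairwise non-isomorphic
indecomposables $X_i$. The radical of $\End(Y)$ consists of the matrices
with entries in the spaces $J_{X_i}$ and $\Hom(X_i,X_j)$, $i\neq j$. Hence
models of the $X_i$ yield a model of $Y$ over the algebraic closure of the
compositum of their fields, and $p(Y)\leq\sum p(X_i)$.

\medskip
\noindent\emph{Step 3. Let $M$ be the $R_\Omega$-module given by two
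$n\times n$ matrices whose entries are algebraically independent over $K$.
Then $p(\Phi M)\geq n^2$.}

Put $d=rn$ and $o=o(\Phi M)$, and consider the morphism
$$\mu:\GL_d\times\mathbb A^{2n^2}\to\Rep_d,\qquad (g,N)\mapsto g\cdot\Phi N.$$
If $\Phi$ sends a self-extension $M'$ of $M$ to a split extension, then
$M'\cong M\oplus M$. Comparing dimensions after applying $\Hom(M,-)$, we
see that the original extension splits. So $\Phi$ is injective on
$\Ext^1(M,M)$, a space of dimension $n^2+\dim\End(M)$. The differential of
$\mu$ at $(1,M)$ thus has rank at least $o+n^2$. As the source of $\mu$ is
smooth, its image has dimension at least $o+n^2$.

On the other hand, let $T\in\Rep_d(k)$ come from a model of $\Phi M$ of
least transcendence degree. Let $\mathcal V$ be the smallest closed
subvariety defined over $\overline K$ which contains the point $T$. Then
$\dim\mathcal V\leq p(\Phi M)$ and, by semicontinuity, the orbit of each
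point of $\mathcal V$ has dimension at most $o$. So the closure of
$\GL_d\cdot\mathcal V$ has dimension at most $o+p(\Phi M)$. This closure is
$\GL_d$-stable, is defined over $\overline K$ and contains $\Phi M$. Since
$M$ is generic, it contains the image of $\mu$, and Step 3 follows.

\medskip
Steps 2 and 3 give $n^2\leq crn$ for every $n$, a contradiction.
\end{proof}

\begin{proposition}\label{finite}
If $K$ is finite, then \textup{(\ref{bound})} fails for every $c$.
\end{proposition}

\begin{proof}
Assume (\ref{bound}). Let $k$ be the extension of $K$ of degree $m$, and
put $q=|k|$. For an $A_k$-module $T$, let $T^\sigma$ be its twist by
$\sigma\in\mathrm{Gal}(k/K)$, so that
\begin{equation}\label{twists}
k\otimes T\cong\Hom_K(k,T)\cong\bigoplus_\sigma T^\sigma.
\end{equation}

Let $Y$ be an indecomposable $A_k$-module. By (\ref{twists}), it is a
direct summand of $k\otimes X$ for some indecomposable $A$-module $X$.
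Hence $Y\cong X^h$ over $A$, for some $h$. The common kernel $(tX)^h$ of
$\rad\End_A(Y)$ is stable under $\End_A(Y)$, so it is an $A_k$-submodule.
Let $\delta\geq1$ be its dimension over $k$, and let $T$ be the quotient of
$Y$ by it. Then $T\cong\oX^h$ over $A$. Put
$\rr_\sigma=\rad\End_{A_k}(T^\sigma)$. Since $Y$ is indecomposable and
larger than $T^\sigma$, the space $\rr_\sigma$ contains all composites
$T^\sigma\to Y\to T^\sigma$.

\medskip
\noindent\emph{Step 1. The space
$L=\bigcap_\sigma L(Y;T^\sigma,\rr_\sigma)$ has dimension at most $c\delta$
over $k$.}

Since $k/K$ is separable, restriction of scalars embeds
$\Ext^1_{A_k}(Y,Y)$ in
$$\Ext^1_A(Y,Y)=M_h(\Ext^1_A(X,X)).$$
Let $\xi\in L$ have middle term $Y'$. By (\ref{twists}) and adjunction,
$\xi$ satisfies (L1) over $A$ with respect to $\oX$. It also satisfies
(L2). Otherwise $k\otimes Y'$ and $k\otimes T$ would have a common non-zero
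direct summand, and then so would $Y'$ and some $T^\sigma$. By Lemma
\ref{linear}$(b)$, the entries of the matrix $\xi$ satisfy (L1) and (L2).
In particular, they are annihilated by $J_X$.

Now $D=D_X$ is a finite field and $\End_A(Y)/\rad\End_A(Y)=M_h(D)$. By
separability, the image $E$ of $\End_{A_k}(Y)$ in $M_h(D)$ is the
centralizer of $k$. It is semisimple and local, hence a field. It contains
$D$ and $k$, so it is its own centralizer and $[E:D]=h$. By (L3), $\xi$
commutes with $E$. In particular it commutes with $D$, so its entries are
loops at $X$. The $M_h(D)$-bimodule $M_h(L(X))$ is a direct sum of
$\ell(X)$ copies of $M_h(D)$, and its elements commuting with $E$ form
$\ell(X)$ copies of $E$. Therefore
$$\dim_KL\leq h\dim_KL(X)\leq ch\dim_KtX=cm\delta.$$

\medskip
Let $\nu_m(d)$ be the number of isomorphism classes of $A_k$-modules of
dimension $d$. We write $\preceq$ for an inequality which holds, for fixed
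$d$ and all $m$, up to a factor which is polynomial in $m$.

\medskip
\noindent\emph{Step 2. We have $\nu_m(d)\preceq q^{cd}$.}

By induction on $d$, it is enough to count the indecomposable modules $Y$.
Fix $\delta$, the number $o=o(Y)$ and the isomorphism class of $T$. For $T$
there are $\nu_m(d-\delta)\preceq q^{c(d-\delta)}$ choices.

Let $\mathcal P$ consist of the equations of $\Rep_d$ and the members of all
the sets $\mathcal P(T^\sigma,\rr_\sigma)$. Its cardinality is at most
linear in $m$, and its members have bounded degrees. Let $Y\in\Rep_d(k)$ be
indecomposable with the fixed data. By Lemma \ref{equations} and Step 1, the
differentials at $Y$ of the members of $\mathcal P$ which vanish at $Y$
have a common kernel of dimension $a\leq o+c\delta$. So $Y$ is a solution,
with invertible Jacobian matrix, of a system formed by $s-a$ members of
$\mathcal P$ and $a$ equations assigning values in $k$ to coordinates.

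The number of such systems is $\preceq q^{o+c\delta}$. By B\'ezout's
theorem, each has a bounded number of solutions with invertible Jacobian
matrix. On the other hand, the isomorphism class of $Y$ contains
$$|\GL_d(k)|/|\mathrm{Aut}(Y)|\geq q^o/4$$
points. The number of classes with the fixed data is therefore
$\preceq q^{c\delta}$, and Step 2 follows.

\medskip
\noindent\emph{Step 3. We have $\nu_m(rn)\geq q^{n^2}/(mn+1)^n$.}

There are at least $q^{2n^2}/|\GL_n(k)|\geq q^{n^2}$ isomorphism classes of
$R_k$-modules $M$ of dimension $n$, and each $\Phi M$ is an $A_k$-module of
dimension $rn$. If $\Phi M'\cong\Phi M$, then $M'\cong M$ over $R$, so $M'$
is a direct summand of $k\otimes M$. The latter has at most $mn$
indecomposable summands, and $M'$ has at most $n$. This leaves at most
$(mn+1)^n$ possibilities for $M'$.

\medskip
Letting $m$ tend to infinity in Steps 2 and 3, we get $n^2\leq crn$ for
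every $n$, a contradiction.
\end{proof}

\section{The conjectures of Ringel and Prest}\label{ringel}

We can now prove the main result of the paper and draw its consequences.

\begin{theorem}\label{main}
Let $C$ be a coalgebra over an arbitrary field $K$. The following
statements are equivalent:
\begin{enumerate}[$(a)$]
\item $C$ is wild.
\item The numbers $\ell(X)$, for finite dimensional indecomposable
comodules $X$, have no finite upper bound.
\item Some finite dimensional indecomposable comodule $X$ has
$\ell(X)\geq3$.
\item There are a finite dimensional indecomposable comodule $Z$, a finite
dimensional division algebra $D$ and an exact functor $F:\Mod R\to\M^C$,
given by a bimodule which is free of finite rank over $R$, such that the
spaces $\Hom_C(FM,FN)_Z$ form a nilpotent ideal and there are isomorphisms
$$\Hom_C(FM,FN)/\Hom_C(FM,FN)_Z\cong D\otimes\Hom_R(M,N),$$
which respect composition and send the class of $Ff$ to $1\otimes f$.
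\end{enumerate}
\end{theorem}

\begin{proof}
$(a)\Rightarrow(b)$. Let $H$ be as in Lemma \ref{reduction}. By Propositions
\ref{infinite} and \ref{finite}, $\ell$ is unbounded on $H$-comodules. For
an $H$-comodule $X$ we have $\Ext^1_H(X,X)\subseteq\Ext^1_C(X,X)$, and a
loop over $H$ is a loop over $C$.

$(b)\Rightarrow(c)$ is clear, and $(c)\Rightarrow(d)$ is Theorem
\ref{three}.

$(d)\Rightarrow(a)$. If $FM\cong FN$, then $D\otimes M\cong D\otimes N$ as
$R$-modules. For finite dimensional $M$ and $N$, the Krull--Remak--Schmidt
theorem gives $M\cong N$. It remains to compose $F$ with a fully faithful
exact functor $\fmod\Gamma\to\fmod R$.
\end{proof}

Over an algebraically closed field we obtain Ringel's conjecture.

\begin{corollary}\label{controlled}
Let $K$ be algebraically closed. Every wild coalgebra, and every wild
finite dimensional algebra, is controlled wild, controlled by a single
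finite dimensional indecomposable object. A coalgebra is tame if and only
if $\ell(X)\leq2$ for every finite dimensional indecomposable comodule $X$.
\end{corollary}

\begin{proof}
In Theorem \ref{main}$(d)$ we have $D=K$. Hence $F$ is faithful and
\begin{equation}\label{split}
\Hom_C(FM,FN)=F\Hom_R(M,N)\oplus\Hom_C(FM,FN)_Z
\end{equation}
for all $R$-modules $M$ and $N$. The second summands form a nilpotent
ideal, so they lie in the radical. In particular, $F$ preserves
indecomposables, and our notion of wildness is the usual one. The last
assertion now follows from Theorem \ref{main} and the tame--wild dichotomy
\cite{Drozd,Iovanov}.
\end{proof}

\begin{remark}
The controlling object cannot be dispensed with. Over a colocal coalgebra,
every finite dimensional comodule of length at least two has a non-zero
nilpotent endomorphism, so there is no full embedding of $\fmod R$. Over a
field which is not algebraically closed, we do not claim that $D$ can be
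taken to be $K$.
\end{remark}

Since (\ref{split}) holds for modules of any dimension, the decomposition
pathologies of the free algebra are present in every wild case. Recall that
a non-zero module is \emph{superdecomposable} if it has no indecomposable
direct summand.

\begin{corollary}\label{corner}
Let $K$ be algebraically closed.
\begin{enumerate}[$(a)$]
\item Let $C$ be a wild coalgebra. For every $K$-algebra $B$ there is a
comodule $Y$ such that $\End_C(Y)$ is a split extension of $B$ by a
nilpotent ideal. If $B$ is finite dimensional, $Y$ can be chosen finite
dimensional.
\item Every wild finite dimensional algebra has a superdecomposable
pure-injective module.
\end{enumerate}
\end{corollary}

\begin{proof}
$(a)$. By (\ref{split}), it is enough to write $B=\End_R(M)$. By
\cite{GM}, $B$ is the endomorphism algebra of a vector space with four
distinguished subspaces, that is, of a module over a finite dimensional
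path algebra. Now apply the full embedding of \cite{Brenner}. If $B$ is
finite dimensional, apply it instead to the regular module over
$B^{\mathrm{op}}$.

$(b)$. The algebra $R$ has no uniform left ideals, so the injective envelope
$M$ of ${}_RR$ is superdecomposable. Idempotents lift modulo nilpotent
ideals, so $FM$ is superdecomposable by (\ref{split}). A module $N$ is
pure-injective if and only if, for every set $I$, the summation map
$N^{(I)}\to N$ extends to $N^I$ \cite[Theorem 7.1]{JL}. Since $F$ commutes
with direct sums and products, $FM$ is pure-injective.
\end{proof}

Finally, we prove that wildness implies undecidability. The converse
implication, which is also part of Prest's conjecture, is not considered
here. For algebraically closed fields the result follows from Corollary
\ref{controlled} and \cite{GP}. We give a direct argument for all fields,
using the customary reduction to a word problem \cite{Baur,Prest88}.

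\begin{corollary}\label{undecidable}
Let $A$ be a wild finite dimensional algebra over an arbitrary field. The
first order theory of $A$-modules is undecidable. This is already so for
the sentences which involve only a certain finite set of elements of $A$.
\end{corollary}

\begin{proof}
By Theorem \ref{main}, the constructions of Section \ref{embedding} are
available. Let $P=(K^3,K\omega)$, where $\omega=\sum_ie_i\otimes e_i$. For
an $A$-module $Y$, let $\rho(Y)\subseteq G(Y)^3$ be the subspace obtained by
restricting the morphisms $Y(P)\to Y$ to the three submodules
$X\otimes e_i$. Since $X$ and $Y(P)$ are finite dimensional, morphisms from
them to $Y$ are tuples of elements of $Y$ satisfying finitely many linear
equations. Thus $G(Y)$ and $\rho(Y)$ are interpreted in $Y$ by fixed
formulas.

There is therefore a sentence $\theta$ saying that the first projection
$\rho(Y)\to G(Y)$ is bijective. When it holds, $\rho(Y)$ is the graph of two
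linear operators, which make $G(Y)$ an $R$-module. The morphisms
$P\to P_M$ are the triples $(v,xv,yv)$ with $v\in M$. By Lemma \ref{G} and
Proposition \ref{full}$(a)$, the module $FM$ satisfies $\theta$, and
$G(FM)\cong D\otimes M$ as an $R$-module.

Choose a finitely presented monoid $S$ with generators $x,y$ and
undecidable word problem \cite{Hall}. For words $u$ and $w$, let
$\theta_{u,w}$ be the following sentence: if $\theta$ holds and the two
operators on $G(Y)$ satisfy the relations of $S$, then they satisfy $u=w$.
It can be computed from $u$ and $w$. If $u=w$ in $S$, it holds in every
$A$-module. Otherwise it fails in $FM$, where $M$ is the monoid algebra
$KS$. So the word problem of $S$ reduces to the theory of $A$-modules.
\end{proof}

\end{document}
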